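\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\w}{\mathfrak w}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Global sharp interface limit of the nonlocal Cahn--Hilliard equation]{The global sharp interface limit of the nonlocal Cahn--Hilliard equation with singular potential}
\author{Claude}
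\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlocal Cahn--Hilliard equation with logarithmic potential as the range of the interaction tends to zero. For initial data of bounded energy containing both phases, a subsequence of solutions converges for all times, through any topological change, to a varifold solution of the Mullins--Sekerka problem. This holds in every dimension for nondegenerate mobilities, and in dimensions two and three for the degenerate mobility of Giacomin and Lebowitz. The main step is a static theorem, valid in every dimension: if the chemical potentials are bounded in $H^1$, the energy concentrates on an integral varifold satisfying the Gibbs--Thomson law. Modica's inequality, on which the local theory rests, is not available here. We replace it with an averaged monotonicity formula and a sliding argument.
\end{abstract}
\maketitle

\section{Introduction}

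A binary mixture cooled below its critical temperature splits into regions occupied by two stable phases. Diffuse interface models describe the mixture by an order parameter $\phi\in[-1,1]$ which passes from one phase to the other across a layer of width $\e$. The classical example is the local Cahn--Hilliard equation, the conserved gradient flow of $\int\frac\e2|\nabla\phi|^2+\frac1\e W(\phi)$ for a double well $W$. Starting from a particle system, Giacomin and Lebowitz \cite{GL1} obtained a different model. On the torus $\T=\R^N/\mathbb Z^N$ its free energy is
\begin{equation}\label{energy}
\E_\e(\phi)=\frac1{4\e}\int_\T\int_{\R^N}J(z)|\phi(x+\e z)-\phi(x)|^2\,dz\,dx+\frac1\e\int_\T W(\phi)\,dx,
\end{equation}
where $J$ is a fixed interaction kernel, $W(s)=F(s)-s^2/2+\text{const}$, and
\begin{equation}\label{F}
F(s)=\frac\theta2\big((1+s)\ln(1+s)+(1-s)\ln(1-s)\big),\qquad 0<\theta<1 .
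\end{equation}
The wells of $W$ are two points $\pm s_*\in(-1,1)$. With $J_\e=\e^{-N}J(\cdot/\e)$, the nonlocal Cahn--Hilliard equation reads
\begin{equation}\label{CH}
\partial_t\phi=\dv(m(\phi)\nabla\mu),\qquad \e\mu=F'(\phi)-J_\e*\phi .
\end{equation}
The particle system gives the mobility $m(s)=1-s^2$, and the case $m\equiv1$ is also widely studied. The range of the interaction is comparable to the width of the layer, so \eqref{CH} is not a perturbation of the local equation.

For fixed $\e$ the problem is well understood. With constant mobility, Gal, Giorgini and Grasselli \cite{GGG} established well-posedness and, in dimension two, strict separation from $\pm1$. Poiatti \cite{Poi} proved strict separation in dimension three and deduced convergence to equilibrium. Their estimates depend on $\e$ and do not describe the motion of the phases. On that question, Giacomin and Lebowitz \cite{GL2} predicted by formal asymptotics that $\phi\to s_*(2\chi_{E_t}-1)$ as $\e\to0$, where $E_t$ moves by the Mullins--Sekerka law
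\begin{equation}\label{MS}
\partial_t\phi=\dv(m(\phi)\nabla\mu),\qquad 2s_*\mu=\sigma H\ \text{ on }\partial E_t .
\end{equation}
Here $H$ is the mean curvature and $\sigma$ the surface tension. Solutions of \eqref{MS} can develop singularities, as droplets vanish or merge. A statement about the whole evolution therefore requires weak solutions.

For the local equation, Alikakos, Bates and Chen \cite{ABC} proved convergence for specially prepared data while the limit is smooth. Chen \cite{Chen} proved global convergence to varifold solutions for data of bounded energy. Integrality of the limit interface is due to Hutchinson and Tonegawa \cite{HT} for critical points, and to Tonegawa \cite{Ton} for potentials in $W^{1,p}$ with $p>N/2$; see also \cite{RT}. For the uniqueness theory of weak solutions of \eqref{MS} we refer to \cite{HS,FHLS}. For the nonlocal model, the $\Gamma$-limit of \eqref{energy} was found by Alberti and Bellettini \cite{AB}, stability of planar fronts was proved in \cite{CO}, and Orlandi \cite{Orl} obtained spectral estimates aimed at the smooth regime. We know of no convergence result for \eqref{CH} that covers general data or continues past singularities.

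The obstruction is specific. The arguments in \cite{Chen,HT,Ton} control the positive part of the discrepancy $\frac\e2|\nabla\phi|^2-\frac1\e W(\phi)$, following Modica \cite{Mod}. This is what makes the limit stress a varifold and what gives a monotonicity formula. No such estimate is known for a general kernel $J$.

In this paper we prove the global convergence of \eqref{CH} to \eqref{MS} (Theorem \ref{dynamic}). It follows from a nonlocal counterpart of the theorems of Hutchinson and Tonegawa (Theorem \ref{static}), which needs only an $H^1$ bound on $\mu$ in every dimension. The proof has three ingredients.

First, a Fourier inequality shows that the locally averaged stress tensor has positive trace on every two-dimensional plane. It need not be nonnegative, but it has at most one small eigenvalue. Second, we prove that this alone gives a monotonicity formula on average: up to a bounded error, the distribution of the logarithm of the density ratio increases with the scale. This prevents the energy both from concentrating and from spreading. Third, we slide spherical barriers against the patterns seen at scale $\e$. Unless almost all these patterns are planar fronts, their energy must grow faster than that of a hypersurface, which the second step excludes.

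Several ideas come from elsewhere. That rank conditions on a tensor of bounded divergence restrict concentration is the theme of \cite{DR,DDG}, and heat extensions were used for related purposes by Stolyarov \cite{Sto}. Our formula uses Hamilton's matrix inequality \cite{Ham}. Bethuel \cite{Bet} proved rectifiability without Modica's inequality for planar Allen--Cahn systems, by other means. The barriers adapt those of Savin \cite{Sav}. Measures on microscopic patterns go back to \cite{AM}, and we combine them with the mass transport principle \cite{BLPS}. The last step of the integrality proof follows Allard \cite{All86}.

Section \ref{setting} fixes the assumptions and the notation. Section \ref{prel} contains the three ingredients just described. The main theorems are stated and proved in Section \ref{main}, where Remark \ref{limits} lists what is left open. Section \ref{cons} gives two consequences.

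\section{Mathematical Setting}\label{setting}

Let $N\ge2$. Functions on $\T$ are regarded as periodic functions on $\R^N$, and $\overline f$ is the mean of $f$. We write $k_\e=\e^{-N}k(\cdot/\e)$ for a kernel $k$, and $\tau_yv=v(y+\cdot)$. The potential is \eqref{F}, and we assume:
\begin{itemize}
\item[$(H_1)$] $J\in C_c^\infty(B_1)$ is radial and nonnegative, and $\int J=1$. If $N=2$, it is nonincreasing in $|z|$.
\item[$(H_2)$] Either $m$ is continuous and positive on $[-1,1]$, or $m(s)=1-s^2$ and $N\in\{2,3\}$.
\end{itemize}
By $(H_1)$, the marginal $J_1(t)=\int J(t,z')\,dz'$ is even and nonincreasing for $t>0$. For $N\ge3$ this holds for every nonnegative radial kernel.

Let $P(s)=(F')^{-1}(s)=\tanh(s/\theta)$. Then $s_*$ is the positive fixed point of $P$, and $F''(s_*)>1$. We normalize $\min W=0$, so that $W\asymp d^2$ on $[-1,1]$, where $d(s)=\big||s|-s_*\big|$. The \emph{instanton} is the smooth odd function $q$ with
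\[
q=P(J_1*q),\qquad q'>0,\qquad 0<s_*-|q(t)|\le Ce^{-c|t|},\qquad q'(t)\le Ce^{-c|t|};
\]
see \cite{DOPT} and \cite[Ch.~8]{Pre}. An \emph{entire solution} is a function $v:\R^N\to[-1,1]$ with $v=P(J*v)$. Examples are the \emph{planar fronts} $q_{\nu,a}(y)=q(\nu\cdot y+a)$, with $|\nu|=1$ and $a\in\R$.

For $v:\R^N\to[-1,1]$, the energy density and the stress at the origin are
\begin{align*}
e[v]&=W(v(0))+\frac14\int J(z)|v(z)-v(0)|^2dz,\\
T[v]&=\Big(W(v(0))+\frac12\int J(z)|v(z)-v(0)|^2dz\Big)I
+\frac14\int\!\!\int_0^1z\otimes\nabla J(z)\,|v(z-\lambda z)-v(-\lambda z)|^2d\lambda\,dz .
\end{align*}
The matrix $T[v]$ is symmetric. The surface tension is $\sigma=\int_\R e[q_{\nu,a}]\,da$. Given $\phi:\T\to[-1,1]$, we put $\phi^x=\phi(x+\e\,\cdot)$ and
\[
e_\e(x)=\e^{-1}e[\phi^x],\qquad T_\e(x)=\e^{-1}T[\phi^x],\qquad u=P(J_\e*\phi).
\]
An \emph{$\e$-state} is a pair $(\phi,\mu)$ with $|\phi|<1$ a.e., $\mu\in H^1(\T)$ and $\e\mu=F'(\phi)-J_\e*\phi$. In that case $\phi=P(J_\e*\phi+\e\mu)\in H^1(\T)$.

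A \emph{varifold} is a finite measure $V$ on $\T\times S^{N-1}$. Its weight $\|V\|$ is its projection to $\T$, and $\delta V(X)=\int(I-\nu\otimes\nu):DX\,dV$. It is called rectifiable, or integral, if the underlying unoriented varifold is. Fix a smooth nondecreasing $\Psi$ with $\Psi=0$ on $(-\infty,-s_*/2]$ and $\Psi=1$ on $[s_*/2,\infty)$. We associate with $\phi$ the varifold
\[
\int f\,dV_\e=\int_\T f\big(x,\nabla u/|\nabla u|\big)\,|\nabla\Psi(u)|\,dx .
\]
We use two results of Allard.
\begin{itemize}
\item[(A)] If $\delta V$ is a finite measure, the restriction of $V$ to the set where $\|V\|$ has positive upper $(N-1)$-density is rectifiable \cite[5.5]{All72}; see also \cite{DDG}.
\item[(B)] Let $n_l$ be bounded in $L^1$ of a ball and converge in distributions to a constant. Suppose $\nabla n_l=\dv S_l+h_l$, with $S_l\to0$ in $L^1$ and $h_l$ bounded in $L^1$. Then $n_l$ converges to that constant locally in measure \cite{All86,DDG}.
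\end{itemize}
To recall why (B) holds, let $\eta$ be a cutoff function. Then $\eta n_l-\Delta^{-1}\dv\dv(\eta S_l)$ is precompact in $L^1_{loc}$. The subtracted term tends to zero in distributions, and also in measure by the weak $(1,1)$ inequality.

Constants $c,C$ depend only on $N,J,\theta,m$ and on the bounds assumed in each statement.

\section{Preliminaries}\label{prel}

\subsection{The stress tensor}

\begin{lemma}\label{basic}
Let $\phi:\T\to[-1,1]$, $U=s_*(2\Psi(u)-1)$ and $f=W(u)+|\phi-u|^2$. Then $|u|\le P(1)$, $\e|\nabla u|+\e^2|D^2u|\le C_0$, and for $|z|\le1$
\begin{gather}
W(\phi)+|\phi-U|^2+\e|\nabla U|\le Cf,\label{b1}\\
|\phi(x+\e z)-\phi(x)|^2\le C\Big(f(x)+f(x+\e z)+\int_0^1f(x+\lambda\e z)\,d\lambda\Big),\label{b2}\\
\frac1\e\int_\T f+\int_\T|T_\e|+\|V_\e\|(\T)\le C\E_\e(\phi).\label{b3}
\end{gather}
If $(\phi,\mu)$ is an $\e$-state, then $|\phi-u|\le\e|\mu|/\theta$ and
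\begin{equation}\label{stress}
\int_\T T_\e:DX=\int_\T\phi\dv(\mu X)\qquad\text{for all }X\in C^1(\T;\R^N).
\end{equation}
Finally,
\begin{equation}\label{flat}
\int_\R T[q_{\nu,a}]\,da=\sigma(I-\nu\otimes\nu).
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $u$ and on $\phi-u$ follow from the definitions. We have $|u-U|\le Cd(u)$, and $\nabla U=0$ unless $|u|<s_*/2$. This gives \eqref{b1}. Writing $\phi=U+(\phi-U)$ and using that $U$ is bounded gives \eqref{b2}. Since $|u-\phi|\le C(|J_\e*\phi-\phi|+d(\phi))$, we have $\int f\le C\e\E_\e(\phi)$, and \eqref{b3} follows.

For \eqref{stress}, multiply $\e\mu=W'(\phi)+\phi-J_\e*\phi$ by $-X\cdot\nabla\phi$, integrate by parts and symmetrize:
\begin{multline*}
\e\int\phi\dv(\mu X)=\int W(\phi)\dv X\\
+\frac14\iint\Big[2J_\e(x-y)\dv X(y)+\nabla J_\e(x-y)\cdot(X(x)-X(y))\Big]|\phi(x)-\phi(y)|^2 .
\end{multline*}
Now put $x=y+\e z$, write $X(x)-X(y)=\e\int_0^1DX(y+\lambda\e z)z\,d\lambda$, and take $y+\lambda\e z$ as the new variable.

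The same computation on $\R^N$ shows that the stress of $q_{\nu,0}$ is divergence free. Hence $T[q_{\nu,a}]\nu$ is independent of $a$, and it vanishes because it tends to zero as $|a|\to\infty$. Take $\nu=e_N$ and $i,k<N$. If $\Gamma$ depends only on $z_N$, then $\int z_i\partial_kJ\,\Gamma=-\delta_{ik}\int J\Gamma$. Therefore $\int T_{ik}[q_{\nu,a}]\,da=\sigma\delta_{ik}$.
\end{proof}

We write $\tr_\pi A$ for the trace of a symmetric matrix $A$ on a two-dimensional plane $\pi$.

\begin{lemma}\label{cone}
There are a positive continuous probability density $\omega$ on $\R^N$ and constants $\Lambda,\e_0>0$ with the following property. For every $\e$-state with $\e\le\e_0$, the fields
\[
\varrho=\omega_\e*\big(\e^{-1}W(u)+1+\mu^2\big),\qquad S=\omega_\e*\big(T_\e+(1+\mu^2-\mu\phi)I\big)
\]
satisfy $\int|\dv S|^2/\varrho\le C\|\nabla\mu\|_{L^2}^2$ and
\begin{equation}\label{conecond}
|S|\le\Lambda\varrho,\qquad \tr_\pi S\ge\varrho/\Lambda\quad\text{for every two-dimensional plane }\pi .
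\end{equation}
\end{lemma}

\begin{proof}
Let $Q=4J+z\cdot\nabla_\pi J$. We first show that
\begin{equation}\label{pos}
\iint Q(z)|\psi(y+z)-\psi(y)|^2dy\,dz\ge0\qquad\text{for all }\psi\in L^2(\R^N).
\end{equation}
Put $\hat J(k)=\int J\cos(k\cdot z)\,dz$. An integration by parts gives
\[
\int Q(z)(1-\cos k\cdot z)\,dz=2(1-\hat J)+\frac{|k_\pi|^2}{|k|^2}\,k\cdot\nabla\hat J ,
\]
where $k_\pi$ is the projection of $k$ on $\pi$. By Plancherel's theorem it suffices to prove $2(1-\hat J)+k\cdot\nabla\hat J\ge0$. Since $J_1$ is a mixture of uniform densities on intervals $[-r,r]$, $\hat J$ is a mixture of the functions $\sin t/t$ with $t=r|k|$. For these the inequality reads $2+\cos t\ge3\sin t/t$. It holds because $t-3\sin t/(2+\cos t)$ has derivative $(1-\cos t)^2/(2+\cos t)^2$.

Let $\omega(y)=(2\kappa)^{-N}\exp(-\sum|y_i|/\kappa)$ with $\kappa$ large. We rescale so that $\e=1$, work at the origin, and put $\mathcal F=\int\omega f$. For $|z|\le1$ we have $\omega(y+z)=\omega(y)(1+O(\kappa^{-1}))$. By \eqref{b1} and \eqref{b2}, $\int\omega|T_1|\le C\mathcal F$ and
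\[
\int\omega\tr_\pi T_1\ge2\int\omega W(\phi)+\frac14\iint\omega(y)Q(z)|\phi(y+z)-\phi(y)|^2-\frac C\kappa\mathcal F .
\]
In one variable, $\int e^{-|t|/\kappa}|g-g(0)|\le\kappa\int e^{-|t|/\kappa}|g'|$. Applying this to each coordinate gives $\int\omega|U-b|\le C\kappa\int\omega|\nabla U|$ for $b=\int\omega U$. Hence $\int\omega|\phi-b|^2\le C\kappa\mathcal F$ by \eqref{b1}. For $\psi=\sqrt\omega(\phi-b)$, the function
\[
y\mapsto\psi(y+z)-\psi(y)-\sqrt{\omega(y)}\,(\phi(y+z)-\phi(y))
\]
thus has squared $L^2$ norm at most $C\mathcal F/\kappa$. So \eqref{pos} gives $\int\omega\tr_\pi T_1\ge2\int\omega W(\phi)-C\kappa^{-1/2}\mathcal F$.

Recall that $W(u)\le C(W(\phi)+|\phi-u|^2)$. Fixing $\kappa$ large and scaling back, we get
\[
\omega_\e*\tr_\pi T_\e\ge\omega_\e*\big(c\,\e^{-1}W(u)-C\e\mu^2\big),\qquad \omega_\e*|T_\e|\le C\varrho .
\]
Since $2(1+\mu^2-\mu\phi)\ge1+\mu^2$, this proves \eqref{conecond} for small $\e$. By \eqref{stress}, $\dv T_\e=\mu\nabla\phi$, so $\dv S=\omega_\e*((2\mu-\phi)\nabla\mu)$. The Cauchy--Schwarz inequality then gives $|\dv S|^2/\varrho\le C\omega_\e*|\nabla\mu|^2$.
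\end{proof}

\subsection{An averaged monotonicity formula}
For a density $\varrho$ let $p_s=e^{s\Delta}\varrho$. The quantity $\sqrt s\,p_s$ is a smoothed $(N-1)$-dimensional density ratio at scale $\sqrt s$.

\begin{lemma}\label{mono}
Let $\varrho>0$ and the symmetric matrix field $S$ be Lipschitz on $\T$ and satisfy \eqref{conecond}. Let $G\in C^2(\R)$ be nondecreasing, with $G'+|G''|\le\beta$, and set
\[
\Phi_G(s)=\int_\T p_s\,G\big(\ln(\sqrt s\,p_s)\big)\,dx .
\]
Then, for $0<s_1<s_2\le1$,
\[
\Phi_G(s_1)\le\Phi_G(s_2)+C(N,\Lambda)\,\beta\int_\T\Big(\varrho+\frac{|\dv S|^2}\varrho\Big).
\]
\end{lemma}

\begin{proof}
After multiplying $S$ by $\Lambda$, we may assume $\tr_\pi S\ge\varrho$. Write $p=p_s$, $\ell=\ln p$ and $A=e^{s\Delta}S/p$. The matrix $A$ is bounded, and its two smallest eigenvalues satisfy $\lambda_1+\lambda_2\ge1$. Hence $\lambda_2\ge\frac12$.

A direct computation gives $(\partial_s-\Delta)(p|A|^2)=-2p|\nabla A|^2$. We also have $A\nabla\ell=p^{-1}e^{s\Delta}\dv S-\dv A$, and $\int|e^{s\Delta}\dv S|^2/p\le\int|\dv S|^2/\varrho$ by the Cauchy--Schwarz inequality. Therefore $\mathcal R=|\nabla A|^2+|A\nabla\ell|^2$ satisfies
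\begin{equation}\label{R}
\int_0^1\!\!\int_\T p\,\mathcal R\,dx\,ds\le C\int_\T\Big(\varrho+\frac{|\dv S|^2}\varrho\Big).
\end{equation}
Moreover, $e^{|x|^2/4s}p$ is log-convex on $\R^N$, being an integral of exponentials. This is Hamilton's inequality
\begin{equation}\label{Ham}
D^2\ell\ge-\frac1{2s}I .
\end{equation}

Take $\eta\in C_c^\infty(-\frac14,\frac14)$ with $0\le\eta\le1$ and $\eta=1$ on $[-\frac18,\frac18]$. Where $|\lambda_1|<\frac13$, the eigenvalue $\lambda_1$ is simple with a uniform gap. Let $\nu$ be its unit eigenvector and $\xi=\eta(\lambda_1)\nu$, extended by zero. The field $\xi$ is smooth up to a local choice of sign, and all the expressions below are even in $\xi$. Note that $|D\xi|\le C|\nabla A|$.

The part of $\nabla\ell$ orthogonal to $\nu$ is bounded by $2|A\nabla\ell|$. Where $|\lambda_1|\ge\frac18$, all of $\nabla\ell$ is bounded by $8|A\nabla\ell|$. Since derivatives of $\nu$ are orthogonal to $\nu$, we obtain
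\begin{equation}\label{xi}
0\le|\nabla\ell|^2-(\xi\cdot\nabla\ell)^2\le C\mathcal R,\qquad |\nabla\ell\cdot(\xi\cdot\nabla)\xi|\le C\mathcal R .
\end{equation}

Let $\gamma=G'(\ln(\sqrt s\,p))$. Using $\partial_sp=\Delta p$, we find
\[
\Phi_G'(s)=\frac1{2s}\int p\gamma-\int\nabla(p\gamma)\cdot\nabla\ell,\qquad\nabla(p\gamma)=(G'+G'')\,p\nabla\ell .
\]
Put $Y=\xi\dv\xi-(\xi\cdot\nabla)\xi$, so that $\dv(\xi\otimes\xi)=Y+2(\xi\cdot\nabla)\xi$. By \eqref{xi}, an integration by parts and \eqref{Ham},
\begin{align*}
\int\nabla(p\gamma)\cdot\nabla\ell&\le\int(\xi\cdot\nabla(p\gamma))(\xi\cdot\nabla\ell)+C\beta\int p\mathcal R\\
&=-\int p\gamma\Big(\xi\cdot D^2\ell\,\xi+\nabla\ell\cdot\big(Y+2(\xi\cdot\nabla)\xi\big)\Big)+C\beta\int p\mathcal R\\
&\le\frac1{2s}\int p\gamma-\int\gamma\nabla p\cdot Y+C\beta\int p\mathcal R .
\end{align*}
Here $\gamma\nabla p=\nabla\Gamma$, where $\Gamma=\int_0^pG'(\ln(\sqrt s\,t))\,dt\in[0,\beta p]$. Since $\dv Y=(\dv\xi)^2-\tr\big((D\xi)^2\big)$,
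\[
\Big|\int\gamma\nabla p\cdot Y\Big|=\Big|\int\Gamma\dv Y\Big|\le C\beta\int p\mathcal R .
\]
Thus $\Phi_G'\ge-C\beta\int p\mathcal R$, and \eqref{R} concludes the proof.
\end{proof}

\subsection{Entire solutions}
Let $\X$ be the set of $v\in C^{1,1}(\R^N)$ with $|v|\le P(1)$ and $|\nabla v|+|D^2v|\le C_0$. With local $C^1$ convergence it is a compact metrizable space. It contains all the entire solutions and all the rescalings $u^x$. Put $\X_0=\X\setminus\{s_*,-s_*\}$ and $Z(v)=\{|v|<s_*/2\}$.

An entire solution satisfies $\sup v\le P(\sup v)$ and $\inf v\ge P(\inf v)$. Hence $|v|\le s_*$, and $Z(v)\neq\emptyset$ unless $v\equiv\pm s_*$. We call a point $y$ \emph{$K$-pure} if $d(v)<1/K$ on $\overline B_{2K}(y)$.

\begin{lemma}\label{slide}
There are constants $K_0,C$ and a decreasing family of compact sets $\mathcal P_K\subset\X_0$, $K\ge K_0$, whose intersection consists of planar fronts, such that for every entire solution $v$ and every $R\ge K\ge K_0$
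\[
\big|\{y\in B_R:\ y\text{ is $K$-pure},\ \dist(y,Z(v))<R\}\big|\le CR\,\big|\{x\in B_{5R}:\tau_xv\in\mathcal P_K\}\big| .
\]
\end{lemma}

\begin{proof}
By the symmetry $v\mapsto-v$, it suffices to consider the centres $y$ in the first set with $v(y)>0$. For $r\ge K$ define
\[
t(x)=r-|x-y|,\qquad b_r(x)=q(t(x))-\frac1r .
\]
For $|z|\le1$ we have $t(x+z)=t(x)+\hat e\cdot z+O((1+|x-y|)^{-1})$ with a unit vector $\hat e$. Also $(1+|x-y|)(1+|t|)\ge r$. From $F'(q)=J_1*q$ and the decay of $q'$ we get
\[
\mathcal N:=F'(b_r)-J*b_r=-\frac{F''(\tilde q)-1}r+O\Big(\frac{(1+|t|)e^{-c|t|}}r\Big),
\]
where $\tilde q$ lies between $b_r$ and $q(t)$. As $F''(\pm s_*)>1$, there is a constant $A_0$ such that, for $K_0$ large,
\[
|\mathcal N|\le C/r\ \text{ everywhere},\qquad\mathcal N<0\ \text{ where }|t|\ge A_0 .
\]

We have $b_K<v$. On $\overline B_{2K}(y)$ this follows from purity, and elsewhere $b_K\le q(-K)-1/K<-s_*$. On the other hand, $b_{2R}>v$ at a point of $Z(v)\cap B_R(y)$. Far from $y$ we always have $b_r<-s_*$. So there is a first radius $r\in(K,2R)$ at which $w=v-b_r\ge0$ vanishes at some point $x_0$.

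The function $w$ solves $\alpha w=J*w-\mathcal N$, with a coefficient $\theta\le\alpha(x)\le C$. At $x_0$ this gives $\mathcal N\ge0$, so $|t(x_0)|<A_0$ and $x_0\in B_{4R}$. Iterating $J*w\le Cw+C/r$ gives $(J^{*n}*w)(x_0)\le C_n/r$, where $J^{*n}$ is the $n$-fold convolution. For every $L$ some $J^{*n}$ is positive on $\overline B_{L+1}$. Since $w\le C(J*w+1/r)$, we conclude that $w\le C_L/r$ on $B_L(x_0)$. With $\nu=(y-x_0)/|y-x_0|$, and after enlarging $C_L$,
\begin{equation}\label{contact}
\big|v(x)-q\big(t(x_0)+\nu\cdot(x-x_0)\big)\big|\le C_L/r\qquad\text{on }B_L(x_0),\text{ for all }L\in\mathbb N .
\end{equation}

Let $\mathcal P_K$ be the set of $v\in\X$ for which there are $\nu$ and $|a|\le A_0+1$ with $|v-q_{\nu,a}|\le C_{L+1}/K$ on $B_L$ for all $L$. For $K_0$ large these sets have the stated properties.

Tile $\R^N$ by cubes of diameter one. If a cube contains a contact point, then $\tau_xv\in\mathcal P_K$ for all $x$ in the cube, by \eqref{contact}. It remains to show that the centres whose contact point lies in a given cube have outer measure at most $CR$. Among them choose $y'$ whose radius $r'$ is at least half the supremum of the radii. For any other such centre $y$, compare the two estimates \eqref{contact} on the cube. Since $q'>0$, this gives $|\nu-\nu'|\le C/\min(r,r')\le2C/r$. Hence $y=x_0+|y-x_0|\nu$ lies within a bounded distance of the segment $x_0'+[0,3R]\nu'$.
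\end{proof}

\subsection{Bounds on the chemical potential}
We write $\D=\int_\T m(\phi)|\nabla\mu|^2$. Part (ii) below is a strict separation estimate that is uniform in $\e$.

\begin{lemma}\label{mu}
Let $(\phi,\mu)$ be an $\e$-state with $\E_\e(\phi)\le E_0$, and let $\e$ be small.
\begin{itemize}
\item[(i)] If $|\overline\phi|\le s_0<s_*$, then $\|\mu\|_{H^1}\le C(1+\|\nabla\mu\|_{L^2})$.
\item[(ii)] If $N\le3$, $m(s)=1-s^2$, $\e|\nabla\phi|\le C$ and $\D\le\e^{-1/2}$, then $|\phi|\le P(2)<1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\rho$ be a standard mollifier and $X=\nabla\Delta^{-1}(\rho_\delta*\phi-\overline\phi)$. By Lemma \ref{basic}, $\phi$ is within $C\sqrt\e$ in $L^2$ of a function bounded in $BV$, and $\|d(\phi)\|_{L^2}\le C\sqrt\e$. Hence
\[
\int\phi\dv X\ge s_*^2-s_0^2-C(\delta+\sqrt\e)\ge c
\]
for a fixed small $\delta$. By \eqref{stress}, $\overline\mu\int\phi\dv X=\int T_\e:DX-\int\phi\dv((\mu-\overline\mu)X)$. Now use \eqref{b3} and Poincar\'e's inequality.

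(ii) Let $g$ be the truncation of $\e\mu=F'(\phi)-F'(u)$ to $[-1,1]$. Then $|g|\le C|\phi-u|$, so $|\overline g|\le C\sqrt\e$. Where $|g|<1$ we have $|\phi|\le P(2)$. Hence $|\nabla g|\le C/\e$ and $\|\nabla g\|_{L^2}^2\le C\e^2\D$. If $|g|=1$ at some point, then $|g-\overline g|\ge\frac12$ on a ball of radius $c\e$. Sobolev's inequality gives $c\e^{N/3}\le\|g-\overline g\|_{L^6}^2\le C\e^{3/2}$, which is false for small $\e$.
\end{proof}

\section{Main results}\label{main}

Along a sequence $\e_j\to0$ we write $e_j,T_j,V_j,u_j$ for the objects associated with $\phi_j$.

\begin{theorem}\label{static}
Let $N\ge2$ and assume $(H_1)$. Let $\e_j\to0$, and let $(\phi_j,\mu_j)$ be $\e_j$-states with
\[
\sup_j\big(\E_{\e_j}(\phi_j)+\|\mu_j\|_{H^1(\T)}\big)<\infty .
\]
Then there are a set $E$ of finite perimeter, a function $\mu\in H^1(\T)$ and a varifold $V$ such that, along a subsequence, $\phi_j\to\phi=s_*(2\chi_E-1)$ in $L^2$, $\mu_j\rightharpoonup\mu$ in $H^1$, $V_j\rightharpoonup V$, and the following hold.
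\begin{itemize}
\item[(i)] For all continuous $\varphi$ and all $X\in C^1$,
\[
\int\varphi\,e_j\to\sigma\int\varphi\,d\|V\|,\qquad\int T_j:DX\to\sigma\,\delta V(X).
\]
\item[(ii)] The Gibbs--Thomson law holds in the form
\begin{equation}\label{GT}
\sigma\,\delta V(X)=\int_\T\phi\dv(\mu X),\qquad\int_\T X\cdot d\nabla\chi_E=\int X\cdot\nu\,dV\qquad\text{for all }X\in C^1 .
\end{equation}
\item[(iii)] $V$ is integral. Up to a $\|V\|$-null set, its multiplicity is odd on the reduced boundary $\partial^*E$ and even elsewhere.
\end{itemize}
\end{theorem}

A \emph{solution} of \eqref{CH} is a pair $\phi\in C([0,\infty);L^2)$, $\mu\in L^2_{loc}([0,\infty);H^1)$ which is an $\e$-state for a.e.\ $t$, satisfies \eqref{CH} in distributions, and obeys
\begin{equation}\label{diss}
\E_\e(\phi(t))+\int_s^t\D\,d\tau=\E_\e(\phi(s)),\qquad0\le s\le t .
\end{equation}
For existence, see \cite{GGG} when $m\equiv1$, and \cite{GL2} when $m=1-s^2$. In the latter case one takes $\|\phi(0)\|_{L^\infty}<1$, with no uniformity in $\e$. The maximum principle keeps this inequality strict on bounded time intervals, so that $\mu\in L^2_{loc}H^1$. The next definition is an oriented version of Chen's \cite{Chen}.

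\begin{definition}\label{vs}
A \emph{varifold solution} of \eqref{MS} with initial energy $E_0$ consists of
\[
\phi=s_*(2\chi_{E_t}-1)\in C([0,\infty);L^2),\qquad\mu\in L^2_{loc}([0,\infty);H^1),
\]
and a measurable family of varifolds $V_t$, such that:
\begin{itemize}
\item[(a)] $\partial_t\phi=\dv(m(\phi)\nabla\mu)$ in distributions;
\item[(b)] $(E_t,\mu(t),V_t)$ satisfies \eqref{GT} for a.e.\ $t$;
\item[(c)] $\sigma\|V_t\|(\T)+\int_s^t\!\int_\T m(\phi)|\nabla\mu|^2\le\sigma\|V_s\|(\T)$ for a.e.\ $s<t$, and also for $s=0$ with $E_0$ on the right.
\end{itemize}
\end{definition}

\begin{theorem}\label{dynamic}
Assume $(H_1)$ and $(H_2)$. Let $\e_j\to0$, and let $(\phi_j,\mu_j)$ be solutions of \eqref{CH} with $\e=\e_j$ such that
\[
\E_{\e_j}(\phi_j(0))\to E_0<\infty,\qquad\sup_j\big|\overline{\phi_j(0)}\big|<s_* .
\]
Then there is a varifold solution $(\phi,\mu,V_t)$ of \eqref{MS} with initial energy $E_0$ such that, along a subsequence and for every $T>0$,
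\[
\phi_j\to\phi\ \text{ in }C([0,T];L^2),\qquad\chi_{I_j}\mu_j\rightharpoonup\mu\ \text{ in }L^2(0,T;H^1),\qquad e_j\,dx\,dt\rightharpoonup\sigma\|V_t\|\,dt .
\]
Here $I_j=(0,\infty)$ if $m$ is positive. For $m=1-s^2$, $I_j$ is a set of times with $|(0,\infty)\setminus I_j|\to0$.

Moreover, for a.e.\ $t$ there are an integral varifold $V^t$ and a function $w_t\in H^1(\T)$ such that $(E_t,w_t,V^t)$ satisfies (ii) and (iii) of Theorem \ref{static}, and
\[
\|V^t\|(\T)=\|V_t\|(\T),\qquad\int_\T m(\phi(t))|\nabla w_t|^2\le\liminf_j\D_j(t)<\infty .
\]
\end{theorem}

\begin{remark}\label{limits}
Nothing is assumed about the shape of the initial layers, the regularity of the interface, or the convergence of the energy to the perimeter. As in \cite{Chen}, the convergence is subsequential and layers may pile up in the limit. We do not prove that the multiplicity drops out of \eqref{GT}, which is shown in \cite{RT} for the local equation in low dimensions. For this reason $w_t$ may differ from the weak limit $\mu(t)$; two potentials also appear in \cite{HS}. Domains with boundary are not treated. Nor do we settle the problem, recalled in \cite{Poi}, of strict separation for the local equation in dimension three.
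\end{remark}

\subsection{Proof of Theorem \ref{static}}
We write $\e=\e_j$, omit the index $j$ when no confusion arises, and put $\w_j=\e^{-1}W(u_j)\,dx$. By Lemma \ref{basic} we may assume that $\phi_j$, $\mu_j$ and $V_j$ converge as stated, that $\Psi(u_j)\to\chi_E$ in $L^1$, and that $\w_j\rightharpoonup\w$. The second identity in \eqref{GT} follows at once.

Since $|u|\le P(1)$, we have $|W(\phi)-W(u)|\le C|\phi-u|(d(u)+|\phi-u|)$. Also $\|\phi-u\|_{L^2}\le C\e$. Together with \eqref{b2} and \eqref{b3}, this gives
\begin{equation}\label{replace}
\int_\T\Big(\big|e_j-\e^{-1}e[u^x]\big|+\big|T_j-\e^{-1}T[u^x]\big|\Big)dx\le C\sqrt\e .
\end{equation}

\subsection*{Step 1. Two bounds on the distribution of the energy}
We first claim that, for all large $M$ and all $\e\le r\le1$,
\begin{equation}\label{noconc}
\w_j\big(\{x:\w_j(B_r(x))\ge Mr^{N-1}\}\big)\le\frac C{\ln M}.
\end{equation}
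Apply Lemma \ref{mono} to the fields of Lemma \ref{cone}, with $s_1=r^2$ and $s_2=1$. Choose $G$ to rise from $0$ to $1$ on $[\frac14\ln M,\frac12\ln M]$, with $\beta\le C/\ln M$. Since $p_1\le C$, we have $\Phi_G(1)=0$. So the integral of $p_{r^2}$ over $\{rp_{r^2}\ge\sqrt M\}$ is at most $C/\ln M$.

Now $p_{r^2}\ge k*\w_j$, where the kernel $k=e^{r^2\Delta}\omega_\e$ is at least $cr^{-N}$ on $B_{2r}$. If $x$ belongs to the set in \eqref{noconc}, then $rp_{r^2}\ge cM\ge\sqrt M$ on $B_r(x)$. The integral just estimated is therefore at least $c$ times the left side of \eqref{noconc}.

The second bound says that no energy is lost in the tails of the layers:
\begin{equation}\label{tails}
\limsup_j\frac1\e\int_\T\min(d(u),\delta)^2\le C\delta\qquad\text{for all }\delta>0 .
\end{equation}
Choose $\delta_0>0$ small and $\lambda<1$ such that $P'\le\lambda$ within distance $\delta_0$ of $\pm s_*$. Let $Z'=\{x:\sup_{B_\e(x)}d(u)\ge\delta_0\}$. Then $|Z'|\le C\e$, by the Lipschitz bound on $u$ and \eqref{b3}. From
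\begin{equation}\label{ueq}
|u-P(J_\e*u)|\le C\e\,J_\e*|\mu|
\end{equation}
we get $d(u)\le\lambda J_\e*d(u)+C\chi_{Z'}+C\e J_\e*|\mu|$. Iteration gives $d(u)\le d_1+d_2$, with $d_1,d_2\ge0$ and $\|d_1\|_{L^1}+\|d_2\|_{L^2}\le C\e$. Since $\min(d(u),\delta)^2\le2\delta d_1+2d_2^2$, \eqref{tails} follows.

\subsection*{Step 2. The law of the microscopic patterns}
Let $\Q_j$ be the image of $\e^{-1}dx$ under $x\mapsto(x,u^x)$, restricted to $\T\times\X_0$. On a compact subset of $\X_0$, the quantity $\int_{B_L}W(v)$ is bounded below for some $L$. So \eqref{b3} shows that the $\Q_j$ are locally bounded, and a subsequence converges vaguely to a Radon measure $\Q$.

Since $\tau_yu^x=u^{x+\e y}$, the measure $\Q$ is invariant under $(x,v)\mapsto(x,\tau_yv)$. By \eqref{ueq}, $\int|v(0)-P((J*v)(0))|^2d\Q_j\le C\e$. Hence $\Q$ is concentrated on entire solutions.

Call $f\in C(\T\times\X)$ an \emph{observable} if, for $v$ near the two constants $\pm s_*$, we have $|f(x,v)|\le\int W(v(y))\,\kappa(dy)$ for some finite measure $\kappa$ of compact support. Examples are $W(v(0))$, $e[v]$, $T[v]$ and $|\nabla\Psi(v)(0)|$. By \eqref{tails}, small neighbourhoods of the constants contribute little to $\int|f|\,d\Q_j$ for large $j$. Their complements in $\X$ are compact subsets of $\X_0$. Therefore
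\begin{equation}\label{obs}
\frac1\e\int_\T f(x,u^x)\,dx\to\int f\,d\Q\qquad\text{for every observable }f .
\end{equation}

\subsection*{Step 3. Almost every pattern is planar}
Let $\Q'$ be the marginal of $\Q$ on $\X_0$, restricted to the entire solutions that are not planar fronts. It is translation invariant. Suppose $\Q'\ne0$. As $Z(v)$ is open and nonempty, $z_0=\Q'(0\in Z(v))$ is positive, and it is finite. We estimate
\[
a(R)=\Q'\big(\dist(0,Z(v))<R\big)
\]
in two ways.

For the lower bound, put $h(v,y)=\chi_{Z(v)\cap B_R}(y)/|Z(v)\cap B_R|$, with $0/0=0$. Invariance gives the mass transport identity $\iint h(v,y)\,dy\,d\Q'=\iint h(\tau_yv,-y)\,dy\,d\Q'$, that is,
\[
a(R)=\int_{\{0\in Z(v)\}}\int_{B_R}\frac{dy}{|Z(v)\cap B_R(y)|}\,d\Q'\ge\int_{\{0\in Z(v)\}}\frac{|B_R|}{|Z(v)\cap B_{2R}|}\,d\Q' .
\]
The set $\{v:0\in Z(v),\ |Z(v)\cap B_{2R}|>MR^{N-1}\}$ is open, and $W(v)\ge c$ on $Z(v)$. By \eqref{noconc} with $r=2R\e$, its measure is at most $C/\ln M$, uniformly in $R\ge1$. Fix $M$ so that this is at most $z_0/2$. Then
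\begin{equation}\label{lower}
a(R)\ge cz_0R/M\qquad\text{for all }R\ge1 .
\end{equation}

For the upper bound, integrate the inequality of Lemma \ref{slide} with respect to $\Q'$ and divide by $|B_R|$. By invariance,
\[
a(R)\le\Q'(0\text{ is not $K$-pure})+CR\,\Q'(\mathcal P_K).
\]
The first term is the measure of a compact subset of $\X_0$, so it is finite and independent of $R$. Hence $\limsup_{R\to\infty}a(R)/R\le C\Q'(\mathcal P_K)$. The right side tends to zero as $K\to\infty$, because $\bigcap_K\mathcal P_K$ contains only planar fronts. This contradicts \eqref{lower}.

Thus $\Q$ is concentrated on the pairs $(x,q_{\nu,a})$. Translations act by $a\mapsto a+\nu\cdot y$, so $\Q=\tilde V(dx,d\nu)\,da$ for a finite measure $\tilde V$. Apply \eqref{obs} to the observables $\varphi(x,\nabla v(0)/|\nabla v(0)|)\,|\nabla\Psi(v)(0)|$. Since $\int\Psi(q)'=1$, we find $\tilde V=V$. Consequently
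\begin{equation}\label{obs2}
\frac1\e\int_\T f(x,u^x)\,dx\to\int\!\!\int_\R f(x,q_{\nu,a})\,da\,dV(x,\nu).
\end{equation}
Together with \eqref{replace} and \eqref{flat}, this proves (i). Passing to the limit in \eqref{stress} completes the proof of (ii). We also obtain $\w=(\int_\R W(q))\,\|V\|$.

\subsection*{Step 4. Rectifiability}
The densities $\varrho_j$ of Lemma \ref{cone} converge weakly to $\tilde\w=\w+(1+\mu^2)dx$. Let $\Sigma$ be the set where $\tilde\w$ has positive upper $(N-1)$-density. It is Lebesgue null. We claim that $\w$ is concentrated on $\Sigma$.

For $b$ large, let $G$ rise from $0$ to $1$ on $[-2b,-b]$, with $\beta\le C/b$. At $s=\e^2$ we have $p\ge k_\e*\w_j$, where $k=e^\Delta\omega$ is a fixed positive probability density. If $d(u(y))\ge\delta$, then $\e p\ge c(\delta,L)$ on $B_{L\e}(y)$, by the Lipschitz bound on $u$. Hence, for $b\ge b(\delta,L)$,
\[
\Phi_G(\e^2)\ge\Big(\int_{B_L}k\Big)\,\w_j(\{d(u)\ge\delta\}).
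\]
By \eqref{tails}, $\liminf_j\Phi_G(\e^2)\ge\w(\T)-o_b(1)$, where $o_b(1)\to0$ as $b\to\infty$. We apply Lemma \ref{mono} with $s_1=\e^2$ and a fixed $s_2=s$, and let $j\to\infty$. With $\tilde p_s=e^{s\Delta}\tilde\w$, this gives
\[
\int_\T e^{s\Delta}\big[G(\ln(\sqrt s\,\tilde p_s))\big]\,d\tilde\w\ge\w(\T)-o_b(1),
\]
uniformly in $s\in(0,1]$.

If $x\notin\Sigma$, then $\sqrt s\,\tilde p_s(x+\sqrt s\,z)\to0$ as $s\to0$, for every $z$. So the integrand, which lies in $[0,1]$, tends to zero at $x$. Letting $s\to0$ and then $b\to\infty$, we get $\w(\Sigma)=\tilde\w(\Sigma)\ge\w(\T)$. This proves the claim.

Let $d\nu$ be the uniform probability on $S^{N-1}$, and put
\[
\hat V=\sigma V+\tfrac N{N-1}(1+\mu^2-\mu\phi)\,dx\,d\nu .
\]
Its weight is comparable to $\tilde\w$. By \eqref{GT}, $\delta\hat V(X)=\int(\phi-2\mu)\nabla\mu\cdot X$, which is a finite measure. By (A), the restriction of $\hat V$ to $\Sigma$ is rectifiable. This restriction is $\sigma V$.

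\subsection*{Step 5. Integrality}
We may assume $|\nabla\mu_j|\,dx\rightharpoonup\mathfrak m$. By standard differentiation theorems, $\|V\|$-almost every point has the following properties, in coordinates centred at that point:
\begin{itemize}
\item $V$ has the tangent plane $\{x_N=0\}$, with a multiplicity $\vartheta\in(0,\infty)$;
\item $\int_{B_r}|\mu|=o(r^{N-1})$ and $\mathfrak m(B_r)=O(r^{N-1})$;
\item $\chi_E(r\,\cdot)$ converges in $L^1_{loc}$ to a function which is constant on each side of the plane. Its jump $\iota$ is $\pm1$ if the point lies in $\partial^*E$, and $0$ otherwise.
\end{itemize}
It suffices to prove that $\vartheta-\iota$ is an even integer.

Let $B'$ be the unit ball of $\R^{N-1}$, and take $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. For an observable $f=f(v)$ define the column integral
\[
\langle f\rangle(x')=\frac1\e\int_\R\zeta(t/r)\,f\big(u^{(rx',t)}\big)\,dt,\qquad x'\in B'.
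\]
We write $o(1)$ for functions whose $L^1(B')$ norm tends to zero when first $j\to\infty$ and then $r\to0$. By \eqref{obs2} and the existence of the tangent plane, the range $|t|\ge r/2$ contributes $o(1)$ to $\langle|f|\rangle$, and
\begin{equation}\label{col}
\limsup_{r\to0}\limsup_j\|\langle f\rangle\|_{L^1(B')}\le C\vartheta\max_\pm\int_\R|f(q_{\pm e_N,a})|\,da .
\end{equation}
It follows that
\begin{equation}\label{col2}
\langle f\rangle=o(1)\qquad\text{whenever }\int_\R f(q_{\pm e_N,a})\,da=0\text{ for both signs}.
\end{equation}
Indeed, let $f^L=L^{-1}\int_0^Lf\circ\tau_{te_N}\,dt$. Then $\|\langle f\rangle-\langle f^L\rangle\|_{L^1}\le C_rL\e$, and $\int|f^L(q_{\pm e_N,a})|\,da\to0$ as $L\to\infty$. So it is enough to apply \eqref{col} to $f^L$.

Let $g(v)=\partial_N\Psi(v)(0)$ and $n=\langle|g|\rangle$. By \eqref{obs2}, $n$ converges weakly to $\vartheta$. By \eqref{flat} and \eqref{col2}, $\langle T_{ik}\rangle=\sigma n\delta_{ik}+o(1)$ for $i,k<N$. Test \eqref{stress} with $X(x)=\zeta(x_N/r)\varphi(x'/r)$, where $\varphi\in C_c^1(B';\R^{N-1})$, and multiply by $r^{2-N}$. Besides the tangential stress, there are three terms:
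\begin{itemize}
\item one pairs $\varphi$ with $\zeta'T_{iN}$, which is supported in $|x_N|\ge r$;
\item one pairs $\dv\varphi$ with a function whose $L^1$ norm is at most $r^{1-N}\int_{B_{3r}}|\mu_j|$;
\item one pairs $\varphi$ with a function whose $L^1$ norm is at most $r^{2-N}\int_{B_{3r}}|\nabla\mu_j|$.
\end{itemize}
All three functions are $o(1)$. Using \eqref{replace}, we obtain
\begin{equation}\label{const}
\nabla n=\dv S'+h',\qquad S'=o(1),\quad h'=o(1).
\end{equation}

Next we count the crossings in each column. Let $\mathcal G\subset\X$ be the open set of those $v$ for which $t\mapsto v(te_N)$ has nonzero derivative on $[-L,L]$, and takes its two end values on opposite sides of $[-s_*/2,s_*/2]$. For $L$ large, $\mathcal G$ contains the compact set $\mathcal C=\{q_{\pm e_N,a}:|q(a)|\le s_*/2\}$. Choose a continuous $\gamma:\X\to[0,1]$ equal to $0$ on $\mathcal C$ and to $1$ outside $\mathcal G$. Then $\langle\gamma|g|\rangle=o(1)$ by \eqref{col}.

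Consider the components of $\{t:|u(rx',t)|<s_*/2\}$. If a component contains a point whose pattern lies in $\mathcal G$, it is a monotone crossing of length at most $2L\e$. If such a crossing lies in $[-r,r]$, it contributes exactly $1$ to $n$ and $\pm1$ to $\langle g\rangle$. Otherwise it lies in $\{|t|\ge r/2\}$. The remaining components contribute at most $\langle\gamma|g|\rangle$. Hence there are integer-valued functions $k^\pm$ on $B'$ with
\[
n=k^++k^-+o(1),\qquad\langle g\rangle=k^+-k^-+o(1).
\]
An integration by parts in $t$ shows that $\langle g\rangle=\iota+o(1)$. Therefore $n-\iota=2k^-+o(1)$.

Finally, take $r_l\to0$ and $j_l\to\infty$ fast enough. By \eqref{const} and (B), $n$ converges to $\vartheta$ locally in measure along this sequence. Thus $\vartheta-\iota\in2\mathbb Z$, and the proof is complete.\qed

\subsection{Proof of Theorem \ref{dynamic}}
The mean of $\phi_j$ is conserved. By \eqref{diss}, the energies and $\int_0^\infty\D_j\,dt$ are bounded.

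\subsection*{Step 1. Compactness}
If $m=1-s^2$, put $I_j=\{t\ge\e^3:\D_j(t)\le\e^{-1/2}\}$. Its complement has measure at most $C\sqrt\e$. In the variables $(x/\e,t/\e^3)$ the equation becomes
\[
\partial_t\phi=\theta\Delta\phi+2\phi\,(\nabla J*\phi)\cdot\nabla\phi-(1-\phi^2)\,\Delta J*\phi .
\]
This is a heat equation with bounded drift and bounded source. Interior estimates give $\e|\nabla\phi_j|\le C$ for $t\ge\e^3$, so Lemma \ref{mu}(ii) applies on $I_j$. In both cases of $(H_2)$ we thus have $m(\phi_j)\ge c$ on $I_j$, and Lemma \ref{mu}(i) gives
\begin{equation}\label{good}
\|\mu_j(t)\|_{H^1}^2\le C(1+\D_j(t))\qquad\text{for a.e. }t\in I_j .
\end{equation}

By Lemma \ref{basic}, $\phi_j(t)$ is within $C\sqrt\e$ in $L^2$ of a bounded subset of $BV\cap L^\infty$. The equation gives $\|\phi_j(t)-\phi_j(s)\|_{H^{-1}}\le C|t-s|^{1/2}$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];L^2)$ for all $T$, and the limit takes the values $\pm s_*$. By \eqref{good}, \eqref{b3} and Helly's theorem, we may also assume that
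\[
\chi_{I_j}\mu_j\rightharpoonup\mu,\qquad V_j(t)\,dt\rightharpoonup V_t\,dt,\qquad\E_{\e_j}(\phi_j(t))\to\E(t)\ \text{ for every }t\ge0 .
\]

The flux $m(\phi_j)\nabla\mu_j$ is bounded in $L^2$, so its part outside $I_j$ tends to zero in $L^1$. Since $m(\phi_j)$ is bounded and converges to $m(\phi)$ in measure, property (a) of Definition \ref{vs} follows. Lower semicontinuity in \eqref{diss} gives
\begin{equation}\label{enlim}
\E(t)+\int_s^t\!\!\int_\T m(\phi)|\nabla\mu|^2\le\E(s),\qquad\E(0)=E_0 .
\end{equation}

\subsection*{Step 2. Identification of the limit}
Fix smooth $\varphi$ and $X$ on $\T$, and let
\[
\Delta_j(t)=\Big|\int\varphi\,e_j(t)-\sigma\int\varphi\,d\|V_j(t)\|\Big|+\Big|\int T_j(t):DX-\sigma\,\delta V_j(t)(X)\Big| .
\]
These functions are uniformly bounded, by \eqref{b3}. For each $M$, the essential supremum of $\Delta_j$ over $\{t\in I_j:\D_j(t)\le M\}$ tends to zero. Otherwise, by \eqref{good}, we could choose times $t_j$ giving a sequence of states that contradicts Theorem \ref{static}(i). The remaining times have measure at most $C/M+o(1)$. Hence $\Delta_j\to0$ in $L^1(0,T)$.

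It follows that $e_j\,dx\,dt\rightharpoonup\sigma\|V_t\|\,dt$. In particular $\E(t)=\sigma\|V_t\|(\T)$ for a.e.\ $t$, and \eqref{enlim} becomes (c). For $\psi\in C_c(0,\infty)$, identity \eqref{stress} gives
\[
\sigma\int\psi\,\delta V_t(X)\,dt=\lim_j\int_{I_j}\psi\int_\T\phi_j\dv(\mu_jX)\,dx\,dt=\int\psi\int_\T\phi\dv(\mu X)\,dx\,dt .
\]
The second identity in \eqref{GT} is the limit of $\int X\cdot\nabla\Psi(u_j)=\int X\cdot\nu\,dV_j$. Letting $X$ range over a countable dense set proves (b).

By Fatou's lemma, $\liminf_j\D_j(t)<\infty$ for a.e.\ $t>0$. Fix such a time and a subsequence realizing the lower limit. Along it, $t\in I_j$ for large $j$, so Theorem \ref{static} applies by \eqref{good}. It provides $V^t$ and $w_t$, with $\sigma\|V^t\|(\T)=\E(t)$. The bound on $w_t$ follows from lower semicontinuity.\qed

\section{Some consequences}\label{cons}

\subsection{Equilibria}
Stationary solutions of \eqref{CH} have constant chemical potential. The $\Gamma$-convergence result of \cite{AB} describes their limits when they are minimizers. We can now describe the limits of all those with bounded energy.

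\begin{corollary}
Assume $(H_1)$. Let $(\phi_j,\mu_j)$ be $\e_j$-states with $\mu_j$ constant, $\e_j\to0$, bounded energy and $\sup_j|\overline{\phi_j}|<s_*$. Along a subsequence, $\mu_j\to\mu\in\R$ and $e_j\,dx\rightharpoonup\sigma\|V\|$ for an integral varifold $V$. Its generalized mean curvature vector is $2s_*\mu\,n_E/(\sigma\vartheta)$ on $\partial^*E$ and zero elsewhere. Here $\vartheta$ is the multiplicity and $n_E$ the inner normal.
\end{corollary}

\begin{proof}
The constants $\mu_j$ are bounded by Lemma \ref{mu}(i), so Theorem \ref{static} applies. By \eqref{GT}, $\sigma\,\delta V(X)=-2s_*\mu\int_{\partial^*E}X\cdot n_E\,d\mathcal H^{N-1}$.
\end{proof}

\subsection{The case without loss of area}

\begin{corollary}
In the setting of Theorem \ref{dynamic}, suppose that
\[
\limsup_j\int_0^T\E_{\e_j}(\phi_j)\,dt\le\sigma\int_0^T\mathcal H^{N-1}(\partial^*E_t)\,dt .
\]
Then $(\phi,\mu)$ is a $BV$ solution of \eqref{MS} on $(0,T)$, in the sense of Luckhaus and Sturzenhecker \cite{LS}. That is, (a) holds and, for a.e.\ $t$ and all $X\in C^1$,
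\[
\sigma\int_{\partial^*E_t}(I-n_{E_t}\otimes n_{E_t}):DX\,d\mathcal H^{N-1}=\int_\T\phi\dv(\mu X).
\]
\end{corollary}

\begin{proof}
By \eqref{GT}, $|\nabla\chi_{E_t}|\le\|V_t\|$, and the assumption forces equality for a.e.\ $t$. The second identity in \eqref{GT} then shows that $\nu=n_{E_t}(x)$ for $V_t$-a.e.\ $(x,\nu)$.
\end{proof}

\end{document}
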